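\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,geometry}
\usepackage[shortlabels]{enumitem}
\numberwithin{equation}{section}
\theoremstyle{definition}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{coro}[thm]{Corollary}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{conv}[thm]{Convention}
\def\A{\mathbb{A}}
\def\C{\mathbb{C}}
\def\E{\mathbb{E}}
\def\F{\mathbb{F}}
\def\Q{\mathbb{Q}}
\def\Z{\mathbb{Z}}
\def\Gal{\operatorname{Gal}}

\title[Polynomial systems in dense sets]{Polynomial systems in dense subsets of finite fields: a mixing criterion}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Consider $r$ polynomial equations in at least $2r+1$ variables, in general position. We determine exactly when they have the expected number of solutions in every product of dense subsets of a finite field of large characteristic. There are two obstructions, an additive identity between rational functions of the individual variables and a dependence between their finite covers. In their absence the count holds with a power saving. As an application, we classify the polynomials $P$ for which $P(x,y)$ is independent of the Schur triple $(x,y,x+y)$.
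\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{The mixing criterion}

This paper concerns polynomial equations over a finite field whose variables are confined to arbitrary dense sets. We first fix the language.

\begin{defn}[Algebraic systems]
A \emph{system} is a smooth, geometrically irreducible, quasi-projective variety $Z$ over $\Q$, together with nonconstant regular functions $x_1,\dots,x_k$ on $Z$, where $k\geq2$. It is \emph{$m$-independent} if every set of at most $m$ of these functions is algebraically independent. For $f_1,\dots,f_k\colon\F_q\to\C$ put
$$\Lambda_Z(f_1,\dots,f_k):=q^{-\dim Z}\sum_{z\in Z(\F_q)}\prod_{l=1}^kf_l(x_l(z)).$$
The system is \emph{mixing} if there is $c>0$ such that
\begin{equation}\label{e:mix}
\Lambda_Z(f_1,\dots,f_k)=\prod_{l=1}^k\E_{t\in\F_q}f_l(t)+O(q^{-c})
\end{equation}
for all $\F_q$ of sufficiently large characteristic and all $1$-bounded $f_1,\dots,f_k$.
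\end{defn}

The problem is to decide which systems are mixing. Single equations have been studied in, among other places, \cite{BT,GyS,Sar}. For the systems $(x,y,P(x,y))$, Tao \cite{Tao} traced the failure of expansion in dense sets to additive structure, multiplicative structure, or a constraint involving finite covers. For two or more equations, the results that we know of rely on a special shape of the system. Examples are the polynomial progressions of Peluse \cite{Pel}, which extend work of Bourgain and Chang \cite{BC}, and the pattern $(x,y,x+y,xy)$ of Green and Sanders \cite{GS}, which extends work of Shkredov \cite{Shk}. Related questions have been treated for finite subsets of $\C$ \cite{BB,ES} and for real oscillatory integrals \cite{Chr}.

We solve the problem for all $m$-independent systems with $k<2m$. Write $K=\C(Z)$ and consider the following conditions.
\begin{enumerate}
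\item[(A)] If $u_1,\dots,u_k\in\C(t)$ and $\sum_lu_l(x_l)$ is constant, then every $u_l$ is constant.
\item[(G)] For all finite Galois extensions $K_l/\C(x_l)$ inside $\overline K$, the restriction map $\Gal(\overline K/K)\to\prod_l\Gal(K_l/\C(x_l))$ is surjective.
\end{enumerate}

\begin{thm}[Mixing criterion]\label{t:main}
An $m$-independent system with $k<2m$ is mixing if and only if it satisfies (A) and (G).
\end{thm}

Suppose that $Z$ is the smooth locus of a geometrically irreducible subvariety of $\A^k$ of codimension $r$, on which any $k-r$ coordinates are independent. The hypothesis then reads $k\geq2r+1$. For linear equations in general position, this is the usual range of the circle method. A practical test for (G) is given in Lemma \ref{l:ram}.

Theorem \ref{t:main} comes from an inverse theorem which assumes neither (A) nor (G).

\begin{defn}[Abelian relations]
An \emph{abelian relation} of a system is an identity $\sum_lv_l(x_l)\,dx_l=0$ on a nonempty open subset of $Z(\C)$, where each $v_l$ is a holomorphic branch of an algebraic function of one variable. An index $i$ is \emph{active} if $v_i\neq0$ in some abelian relation.
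\end{defn}

For an absolutely irreducible $g\in\F_q[t,w]$ that involves $w$, let $\nu_g(t)$ be the number of $w\in\F_q$ with $g(t,w)=0$. Let $\Vert f\Vert_{(D)}$ be the maximum of $\vert\E_tf(t)\nu_g(t)\vert$ over all such $g$ of degree at most $D$.

\begin{thm}[Inverse theorem]\label{t:inv}
Suppose that the system is $m$-independent, that $k<2m$, and that $i$ is not active. Then there are $c,D>0$ such that all $1$-bounded $f_1,\dots,f_k$ satisfy
$$\vert\Lambda_Z(f_1,\dots,f_k)\vert^2\ll\Vert f_i\Vert_{(D)}+q^{-c}.$$
\end{thm}

The pattern $(x,y,x+y,P(x,y))$ has $k=2m$, so it lies just outside this range. Nevertheless Theorem \ref{t:main} leads to a complete answer for it.

\begin{thm}[Polynomial Schur patterns]\label{t:schur}
Let $P\in\Z[x,y]$ be nonconstant. There is $c>0$ such that
\begin{equation}\label{e:schur}
\E_{x,y\in\F_q}f_1(x)f_2(y)f_3(x+y)\bigl(F(P(x,y))-\E F\bigr)=O(q^{-c})
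\end{equation}
for all $\F_q$ of large characteristic and all $1$-bounded $f_1,f_2,f_3,F$, if and only if none of the following identities holds with complex polynomials $u,\alpha,\beta,\gamma,Q$:
\begin{enumerate}[(a)]
\item $u(P(x,y))=\alpha(x)+\beta(y)+\gamma(x+y)$, with $u$ nonconstant;
\item $P(x,y)-a=\alpha(x)\beta(y)\gamma(x+y)Q(x,y)^n$, with $a\in\C$ and $n\geq2$;
\item $P=u(Q(x,y))$, with $\deg u\geq2$.
\end{enumerate}
\end{thm}

\begin{coro}\label{c:col}
Suppose that $P$ satisfies none of (a), (b), (c). Then every $r$-colouring of a field $\F_q$ of large characteristic has $\gg_rq^2$ monochromatic quadruples $(x,y,x+y,P(x,y))$. This applies, for instance, to $P=x^2y^2+x+y$.
\end{coro}

\begin{rem}
We do not settle the mixing problem for general systems with $k\geq2m$. In particular the case of four arbitrary polynomials in two variables is not covered. Our exponents $c$ depend on the system, and we do not compute them.
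\end{rem}

\subsection{Outline of the proof}\label{s:outline}

Most of the paper is spent on Theorem \ref{t:inv}. The plan is to enlarge the image of $Z$ in affine space as far as possible while leaving $\Lambda_Z$ essentially unchanged, and then to describe the varieties that cannot be enlarged.

\textbf{Step 1: doubling.} One application of the Cauchy--Schwarz inequality produces a system with an even number of functions, which can be divided into two groups without either group determining the point up to finitely many choices.

\textbf{Step 2: a chain argument.} For a division of the functions into two groups, we move alternately along the fibres of one group and of the other. The geometry of long chains stabilizes, and this forces the averaging operator to behave like a projection. We may therefore replace $Z$ by a variety of chains. Chains of fibres are a standard device in algebraic geometry \cite{Cam,Kol}. The idea of combining powers of an operator with the Lang--Weil estimate is taken from Tao's spectral proof of the algebraic regularity lemma \cite{TaoB}, which concerns dense graphs.

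\textbf{Step 3: a flat connection.} When no further enlargement is possible, the normal bundle of the image carries a flat connection whose horizontal covectors are abelian relations. Describing abelian relations by a connection is customary in web geometry; see \cite{PP}.

\textbf{Step 4: passing to curves.} Step 3 shows that an inactive coordinate is unconstrained on the enlarged variety, and Theorem \ref{t:inv} follows. To obtain Theorem \ref{t:main}, we apply it to dual functions, one coordinate at a time, as in \cite{PelP}.

\textbf{Organization of the paper.} Section \ref{s:back} contains the facts on fibrations and abelian relations that we need. Steps 1--4 occupy Sections \ref{s:double}--\ref{s:end}. Theorem \ref{t:schur} and Corollary \ref{c:col} are derived in Section \ref{s:schur}. The results that we quote are stated in Appendix \ref{s:A}, and the ``only if'' parts of Theorems \ref{t:main} and \ref{t:schur} are proved in Appendix \ref{s:B}.

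\subsection{Definitions and notations}

\begin{conv}
Unless we say otherwise, varieties are smooth, geometrically irreducible, quasi-projective and defined over $\Q$. Each proof uses finitely many varieties and morphisms, which depend only on the original system. We fix models for them over some ring $\Z[1/N]$ and take the characteristic of $\F_q$ to be large. Implied constants and the exponent $c>0$ may depend on these data, and may change from line to line.
\end{conv}

\begin{itemize}
\item $\E$ denotes an average over a finite set. A function is \emph{$1$-bounded} if its values have modulus at most $1$.
\item To \emph{shrink} a variety is to replace it by a dense Zariski open subset. This changes $\Lambda_Z$ by $O(q^{-1})$ and does not change which indices are active.
\item Open subsets of $Z(\C)$ refer to the classical topology, unless they are called Zariski open.
\item The functions of a system may be indexed by any finite set $L$. For $S\subseteq L$ we write $S^c=L\setminus S$ and $x_S=(x_l)_{l\in S}$. We call $S$ \emph{independent} if these functions are algebraically independent.
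\item $W(Z)$ is the Zariski closure of $x_L(Z(\C))$ in $\C^L$. It is irreducible, but may be singular.
\end{itemize}

\section{Background material for algebraic systems}\label{s:back}

\begin{defn}[Fibration]
A \emph{fibration} is a smooth surjective morphism of varieties whose fibres are geometrically irreducible.
\end{defn}

The base change of a fibration along a morphism of varieties is again a fibration. Indeed, its total space is smooth, and it is geometrically irreducible because it has an open map to a geometrically irreducible base with geometrically irreducible fibres. A fibration also remains one if we shrink the source and replace the target by the image.

\begin{lem}\label{l:stein}
Let $\phi\colon Z\to B$ be a morphism of varieties, and let $M$ be the algebraic closure in $\Q(Z)$ of the function field of $\overline{\phi(Z)}$. After shrinking $Z$, the map $\phi$ factors through a fibration $Z\to X$ with $\Q(X)=M$. The map $X\to B$ is an immersion at a general point.
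\end{lem}
\begin{proof}
Take a model $X$ of $M$. The generic fibre of $Z\dashrightarrow X$ is geometrically irreducible by Theorem \ref{A:irr}. Now shrink, using generic smoothness and Theorem \ref{A:con}. The map from $X$ to $\overline{\phi(Z)}$ is generically finite, and hence generically \'etale.
\end{proof}

\begin{lem}\label{l:fub}
If $\pi\colon Z\to X$ is a fibration of relative dimension $e$, then every fibre over $X(\F_q)$ has $q^e(1+O(q^{-1/2}))$ rational points. In particular $\E_{Z(\F_q)}H\circ\pi=\E_{X(\F_q)}H+O(q^{-1/2})$ for $1$-bounded $H$.
\end{lem}
\begin{proof}
The fibres remain geometrically irreducible in large characteristic by Theorem \ref{A:con}, so Theorem \ref{A:LW} applies to them.
\end{proof}

\begin{lem}\label{l:cont}
For every abelian relation there is a finite set $\Sigma\subset\C$ with the following property: the relation continues analytically to any point at which $x_l\notin\Sigma$ for all $l$, and its nonzero terms stay nonzero. Consequently, if $\iota\colon Z\to Z'$ is a morphism of systems with $x'_l\circ\iota=x_l$ for all $l$, then every index active for $Z'$ is active for $Z$.
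\end{lem}
\begin{proof}
Let $\Sigma$ contain the poles and branch points of all branches of all the $v_l$. The points in question form a dense Zariski open set, which is a connected manifold. Continue the identity along a path in it. For the last assertion, note that $\iota(Z)$ meets the corresponding subset of $Z'$, since the $x_l$ are nonconstant on $Z$. Pull the relation back from such a point.
\end{proof}

\section{A preliminary reduction}\label{s:double}

\begin{defn}[Balanced systems]
Let $s\geq1$ and $L=I\sqcup I'$, where $\vert I\vert=\vert I'\vert=2s$. The \emph{type} of $J\subseteq L$ is $(\vert J\cap I\vert,\vert J\cap I'\vert)$. A system indexed by $L$ is \emph{balanced} if every set of type $(a,b)$ with $a,b\leq s+1$ and $a+b\leq2s+1$ is independent.
\end{defn}

\begin{prop}\label{p:double}
Under the hypotheses of Theorem \ref{t:inv} there is a balanced system $\widetilde Z$, having $i$ as an inactive index, with the following property. For all $1$-bounded $f_1,\dots,f_k$ there are $1$-bounded functions $(\tilde f_l)_{l\in L}$ with $\tilde f_i=f_i$ and
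$$\vert\Lambda_Z(f_1,\dots,f_k)\vert^2\ll\vert\Lambda_{\widetilde Z}(\tilde f)\vert+q^{-1}.$$
\end{prop}
\begin{proof}
Put $s=m-1$. We may assume that $k=2s+1$. Otherwise, multiply $Z$ by an affine space, add its coordinates to the system, and attach the function $1$ to each of them. The new system is $m$-independent, and restriction to a general slice shows that $i$ is still inactive.

Fix $j\neq i$ and shrink $Z$ so that $x_j$ factors through a fibration $\pi\colon Z\to X$ over a curve. Let $\widetilde Z=Z\times_XZ$, with the functions $x_l(z)$ and $x_l(z')$ for $l\neq j$. We index these by $I$ and $I'$, and attach to them $f_l$ and $\overline{f_l}$. The stated inequality is the Cauchy--Schwarz inequality for the sum over $X(\F_q)$.

Any $s$ of the functions $x_l$ with $l\neq j$ are algebraically independent over $\Q(X)$. So any $s$ functions on one factor of $\widetilde Z$ are algebraically independent over the function field of the other factor. Since any $s+1$ functions on that other factor are independent, $\widetilde Z$ is balanced.

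Suppose that $i$ is active for $\widetilde Z$. By Lemma \ref{l:cont}, a relation with $v_i\neq0$ holds near $(z_0,z_0)$ for a general $z_0$. Choose an algebraic curve through $z_0$ on which $x_j$ is a local coordinate, and let $\sigma$ be the local inverse of $x_j$ on this curve. As $x_j$ is also a local coordinate on $X$, the map $z\mapsto(z,\sigma(x_j(z)))$ takes a neighbourhood of $z_0$ into $\widetilde Z$. Under this map, the terms indexed by $I'$ pull back to a single term $v_j(x_j)\,dx_j$ with $v_j$ algebraic. Hence $i$ is active for $Z$, a contradiction.
\end{proof}

\section{A chain argument}\label{s:chain}

This section carries out Step 2 of Section \ref{s:outline}. All systems in it have the same index set $L$.

\begin{defn}[Enlargement]
A system $Z'$ \emph{enlarges} $Z$ if
\begin{enumerate}[(i)]
\item $W(Z)\subseteq W(Z')$;
\item every index that is active for $Z'$ is active for $Z$;
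\item for some $c>0$, we have $\Lambda_{Z'}(f)=\Lambda_Z(f)+O(q^{-c})$ for all $1$-bounded $f=(f_l)_{l\in L}$.
\end{enumerate}
\end{defn}

This relation is reflexive and transitive. By (i), an enlargement of a balanced system is balanced.

\begin{defn}[Rectangular varieties]
Let $S$ be a nonempty proper subset of $L$, and write the points of $\C^L$ as $(u,v)\in\C^S\times\C^{S^c}$. An irreducible subvariety $W\subseteq\C^L$ is \emph{$S$-rectangular} if it has a nonempty open subset $U$ such that
$$(u,v),\ (u',v),\ (u,v')\in U\quad\Longrightarrow\quad(u',v')\in W.$$
It is \emph{rectangular} if this holds for every $S$.
\end{defn}

\begin{prop}\label{p:chain}
For every system $Z$ and every nonempty proper $S\subset L$ there is an enlargement $Z'$ of $Z$ such that either $\dim W(Z')>\dim W(Z)$ or $W(Z)$ is $S$-rectangular.
\end{prop}
\begin{proof}
Apply Lemma \ref{l:stein} to $x_S$ and to $x_{S^c}$, obtaining fibrations $\pi\colon Z\to X$ and $\pi'\colon Z\to Y$. Let $Z_n$ be the variety of chains $(z_1,\dots,z_n)$ with
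$$\pi'(z_1)=\pi'(z_2),\quad\pi(z_2)=\pi(z_3),\quad\pi'(z_3)=\pi'(z_4),\quad\dots$$
Each map $Z_{n+1}\to Z_n$ is a base change of $\pi$ or $\pi'$. So every $Z_n$ is smooth and geometrically irreducible.

\textbf{Step 1: the chains stabilize.} Define $\epsilon_n\colon Z_{2n}\to X\times X$ by $\epsilon_n=(\pi(z_1),\pi(z_{2n}))$. Appending two copies of the last point gives a closed embedding $\iota\colon Z_{2n}\to Z_{2n+2}$ with $\epsilon_{n+1}\circ\iota=\epsilon_n$. The closures of the images of the $\epsilon_n$ are therefore irreducible and increasing. They are equal to a fixed $R$ for all large $n$.

For such $n$, let $M_n$ be the algebraic closure of $\Q(R)$ in $\Q(Z_{2n})$. This is a finite extension of $\Q(R)$. Let $\mathcal O$ be the local ring of $Z_{2n+2}$ at the generic point of $\iota(Z_{2n})$. It contains $\Q(R)$, because $\iota(Z_{2n})$ dominates $R$. It is integrally closed, because $Z_{2n+2}$ is smooth. Hence it contains $M_{n+1}$, and the residue map embeds $M_{n+1}$ in $M_n$ over $\Q(R)$. The degrees $[M_n:\Q(R)]$ are thus non-increasing, and we can fix $n\geq1$ with $M_{n+1}\cong M_n$ over $\Q(R)$.

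By Lemma \ref{l:stein}, dense Zariski open subsets of $Z_{2n}$ and $Z_{2n+2}$ fibre over a common model of $M_n$, compatibly with the maps to $X\times X$. Lemma \ref{l:fub} gives
\begin{equation}\label{e:stab}
\E_{Z_{2n}(\F_q)}H\circ\epsilon_n=\E_{Z_{2n+2}(\F_q)}H\circ\epsilon_{n+1}+O(q^{-1/2})
\end{equation}
for every $1$-bounded function $H$ on $X(\F_q)^2$.

\textbf{Step 2: the enlargement.} Let $Z'=Z_{2n+1}$, with the functions $x_l(z_1)$ for $l\in S$ and $x_l(z_{2n+1})$ for $l\notin S$. The diagonal embedding $Z\to Z'$ gives (i), and together with Lemma \ref{l:cont} it gives (ii).

To prove (iii), let $E_X$ and $E_Y$ be the conditional expectations on $L^2(Z(\F_q))$ with respect to $\pi$ and $\pi'$. Then $A:=E_XE_YE_X$ is self-adjoint and $0\leq A\leq1$. Put
$$F=\prod_{l\in S}f_l(x_l),\qquad G=\prod_{l\notin S}f_l(x_l),$$
so that $E_XF=F$ and $E_YG=G$. Choose $z_1$ uniformly, and then choose each subsequent point of a chain uniformly in the appropriate fibre. By Lemma \ref{l:fub}, the law of a chain of any fixed length is uniform up to a factor $1+O(q^{-1/2})$. It follows that
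\begin{equation}\label{e:ops}
\Lambda_Z(f)=\E(FG)+O(q^{-1/2}),\qquad\Lambda_{Z'}(f)=\E\bigl((A^nF)G\bigr)+O(q^{-1/2}).
\end{equation}
In the same way, (\ref{e:stab}) with $H=F\otimes\overline F$ becomes
\begin{equation}\label{e:proj}
\langle A^n(1-A)F,F\rangle=O(q^{-1/2}).
\end{equation}

Let $\mu$ be the spectral measure of $F$ with respect to $A$. It lives on $[0,1]$ and has mass at most $1$. By the Cauchy--Schwarz and H\"older inequalities,
\begin{align*}
\bigl\vert\E\bigl((F-A^nF)G\bigr)\bigr\vert^2&\leq\Vert E_Y(F-A^nF)\Vert_2^2=\int\lambda(1-\lambda^n)^2\,d\mu\\
&\leq n\int\lambda(1-\lambda)\,d\mu\leq n\Bigl(\int\lambda^n(1-\lambda)\,d\mu\Bigr)^{1/n}.
\end{align*}
Now (\ref{e:ops}) and (\ref{e:proj}) give (iii) with $c=1/(4n)$.

\textbf{Step 3: the case of equal dimensions.} If $\dim W(Z')=\dim W(Z)$, then $W(Z')=W(Z)=:W$. At a general point of $Z(\C)$ the map $Z\to W$ is a submersion, and at its images the maps $X\to\C^S$ and $Y\to\C^{S^c}$ are immersions. So there is a holomorphic section $\sigma\colon U\to Z(\C)$ over an open set $U\subseteq W$ such that these last two maps are injective on $\pi\sigma(U)$ and $\pi'\sigma(U)$.

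If $(u,v),(u',v),(u,v')\in U$, then $\sigma(u',v),\sigma(u,v),\sigma(u,v')$ is a chain. Repeating its last point, we obtain a point of $Z'(\C)$ with image $(u',v')$. Hence $(u',v')\in W$.
\end{proof}

\begin{coro}\label{c:rect}
Every system has an enlargement $Z^*$ such that $W(Z^*)$ is rectangular.
\end{coro}
\begin{proof}
Choose an enlargement for which $\dim W(Z^*)$ is maximal, and apply Proposition \ref{p:chain} to it for each $S$.
\end{proof}

\section{The construction of a flat connection}\label{s:conn}

We turn to Step 3, whose outcome is the following statement.

\begin{prop}\label{p:free}
Let $Z$ be a balanced system such that $W=W(Z)$ is rectangular. If $i$ is not active, then $x_i$ is transcendental over $\C(x_l\colon l\neq i)$.
\end{prop}

Let $\mathcal K=\C(W)$ and let $T$ be the $\mathcal K$-vector space of $\C$-derivations of $\mathcal K$. We regard $T$ as a subspace of $\mathcal K^L$ by means of $\xi\mapsto(\xi x_l)_l$. Write $T_J=T\cap\mathcal K^J$ for the derivations supported in $J$. Let $N=\mathcal K^L/T$, let $r=\dim N$, and let $n_l\in N$ be the image of the $l$-th standard basis vector. Then
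\begin{equation}\label{e:taut}
\sum_l(\xi x_l)\,n_l=0\qquad\text{for all }\xi\in T,
\end{equation}
and $T_J$ is the space of linear relations among the $n_l$ with $l\in J$. A set $J$ is independent if and only if $T\to\mathcal K^J$ is surjective, that is, if and only if the $n_l$ with $l\notin J$ span $N$. In particular $r\leq2s-1$.

\begin{lem}\label{l:pres}
If $(a_l)\in T_S$ and $\xi\in T_{S^c}$, then $(\xi a_l)\in T_S$.
\end{lem}
\begin{proof}
We may assume that $S$ is nonempty and proper. Pass to a smooth open part of the set $U$ in the definition of rectangularity, on which $\xi$ and the $a_l$ are regular and $x_{S^c}$ has constant rank. An integral curve of $\xi$ has the form $(u,v(\tau))$. The slices $U_\tau=\{u'\colon(u',v(\tau))\in U\}$ are manifolds of the same dimension. For small $\tau$, the germ of $U_0$ at $u$ lies in $U_\tau$ by rectangularity. So the tangent space of $U_\tau$ at $u$ does not depend on $\tau$. It contains the vector $(a_l(u,v(\tau)))_l$, and therefore also its derivative in $\tau$. Thus $(\xi a_l)$ is tangent to $W$ on an open set, and hence belongs to $T_S$.
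\end{proof}

Suppose that $J$ is independent and $\xi\in T_J$. By Lemma \ref{l:pres} with $S=J^c$, the formula
$$\nabla_\xi\Bigl(\sum_{l\notin J}a_ln_l\Bigr):=\sum_{l\notin J}(\xi a_l)\,n_l$$
defines a map $N\to N$, which satisfies the Leibniz rule. It does not change if we replace $J$ by the support of $\xi$, so it does not depend on $J$. It is $\mathcal K$-linear in $\xi\in T_J$, and $\nabla_\xi n_l=0$ whenever $\xi x_l=0$.

Call $B\subseteq L$ a \emph{base} if $(n_b)_{b\in B}$ is a basis of $N$. Then $x_{B^c}$ is a transcendence basis of $\mathcal K$. The associated partial derivatives $\xi_j^B$, for $j\notin B$, commute and form a basis of $T$, and $\xi_j^B$ is supported in $B\cup\{j\}$. Call the base \emph{good} if $B\cup\{j\}$ is independent for every $j$. For a good base, let $\nabla^B$ be the connection on $N$ that acts as $\nabla_{\xi_j^B}$ in the direction $\xi_j^B$. It has the following three properties.
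\begin{enumerate}[(C1)]
\item If $l\notin B$ and $\xi x_l=0$, then $\nabla_\xi^Bn_l=0$. This is because $\xi$ is a combination of the $\xi_j^B$ with $j\neq l$.
\item If $J\supseteq B$ is independent, then $\nabla_\xi^B=\nabla_\xi$ for all $\xi\in T_J$. This is because $T_J$ is spanned by the $\xi_j^B$ with $j\in J\setminus B$.
\item If $B\cup\{j,j'\}$ is independent, then the curvature of $\nabla^B$ vanishes on $(\xi_j^B,\xi_{j'}^B)$. This is because it kills the $n_l$ with $l\notin B\cup\{j,j'\}$, and these span $N$.
\end{enumerate}

\begin{lem}\label{l:flat}
There is a good base $B$ such that $\nabla^B$ is flat and, for every $l\in L$ and $\xi\in T$,
\begin{equation}\label{e:par}
\xi x_l=0\quad\Longrightarrow\quad\nabla_\xi^Bn_l=0.
\end{equation}
\end{lem}
\begin{proof}
Every set of type $(s-1,s)$ or $(s,s-1)$ has independent complement, and so contains a base.

\textbf{Case 1: $r\leq2s-2$.} Some base has at most $s-1$ elements in $I$, and some base has at least $r-s+1$ elements in $I$. Any two bases are linked by single exchanges, and $r-s+1\leq s-1$. So there is a base $B$ with at most $s-1$ elements in each of $I$ and $I'$. Every set $B\cup\{j,j'\}$ is then independent. Hence $B$ is good, and $\nabla^B$ is flat by (C3).

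By (C1), it remains to check (\ref{e:par}) for $l\in B$. Since $B$ is independent, the $n_j$ with $j\notin B$ span $N$. So $B'=(B\setminus\{l\})\cup\{j_0\}$ is a base for some $j_0\notin B$. The derivations that kill $x_l$ are spanned by the $\xi_j^{B'}$ with $j\notin B\cup\{j_0\}$. Each such $\xi$ is supported in the independent set $B\cup\{j_0,j\}$. By (C2), we have $\nabla_\xi^Bn_l=\nabla_\xi n_l=0$.

\textbf{Case 2: $r=2s-1$.} Now every set of type $(s-1,s)$ or $(s,s-1)$ is a good base. We use only these bases, and we claim that they all give the same connection. Suppose that two of them lie in a set $J_0$ of type $(s,s)$. Each $J_0\cup\{j\}$ is independent, so by (C2) the two connections agree on every $T_{J_0\cup\{j\}}$. These spaces span $T$. Any two sets of type $(s,s)$ are linked by single exchanges, and consecutive sets share a base. The claim follows. Every index lies outside one of our bases, so (C1) gives (\ref{e:par}).

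Let $\Omega$ be the curvature, a $2$-form with values in $\operatorname{End}(N)$. Let $A\subset I$ have $s$ elements, and choose $B$ of type $(s,s-1)$ with $I\setminus B=A$. The set $B\cup\{j,j'\}$ is independent if $j$ or $j'$ lies in $I'$. By (C3), $\Omega$ can therefore be written using only the $dx_a$ with $a\in A$. The same holds for any set $A'$ obtained from $A$ by replacing an element $a$ with an element of $I\setminus A$. Since $A\cup A'$ is independent, $dx_a$ does not occur in the expression for $\Omega$. As $a\in A$ was arbitrary, $\Omega=0$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{p:free}]
If $n_i=0$, then some derivation sends $x_i$ to $1$ and kills all the other $x_l$, which gives the conclusion. We suppose that $n_i\neq0$ and show that $i$ is active.

Fix a general point of $W$. Since $\nabla^B$ is flat, near this point there is a horizontal holomorphic section $\lambda$ of the dual of $N$ with $\lambda(n_i)\neq0$. By (\ref{e:par}), the differential of $\lambda(n_l)$ is a multiple of $dx_l$. Hence $\lambda(n_l)=v_l(x_l)$ for a holomorphic germ $v_l$. Applying $\lambda$ to (\ref{e:taut}), we get $\sum_lv_l(x_l)\,dx_l=0$.

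It remains to see that each $v_l$ is algebraic. Choose $j\notin B$ with $\xi_j^Bx_l\neq0$, and put $J=B\cup\{j\}$. Fixing the values of $x_{J^c}$ cuts out a germ $\Gamma$ of an algebraic curve through our point, on which $x_l$ is a local coordinate. As $J$ is independent, we can write $n_l=\sum_{h\notin J}a_hn_h$ with $a_h\in\mathcal K$. Then
$$v_l(x_l)=\sum_{h\notin J}a_hv_h(x_h).$$
Each $v_h(x_h)$ on the right is constant on $\Gamma$. So $v_l(x_l)$ restricts to a rational function on $\Gamma$, and $v_l$ is algebraic. Pulling the relation back to $Z$ shows that $i$ is active.
\end{proof}

\section{Completion of the proof of the mixing criterion}\label{s:end}

\subsection{The inverse theorem}

\begin{proof}[Proof of Theorem \ref{t:inv}]
Take $\widetilde Z$ from Proposition \ref{p:double}, and enlarge it to $Z^*$ by Corollary \ref{c:rect}. The system $Z^*$ is balanced and $i$ is inactive for it. It is enough to prove that
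\begin{equation}\label{e:last}
\vert\Lambda_{Z^*}(\tilde f)\vert\ll\Vert f_i\Vert_{(D)}+q^{-1}.
\end{equation}

Let $d=\dim Z^*$. By Proposition \ref{p:free}, the field $\Q(Z^*)$ has a transcendence basis $(x_i,y)$, where $y=(y_1,\dots,y_{d-1})$, such that all the $x_l$ with $l\neq i$ are algebraic over $\Q(y)$. Let $w$ be a primitive element over $\Q(x_i,y)$. After shrinking, $Z^*$ is a Zariski open subset of a hypersurface $\Phi(x_i,w,y)=0$ on which $\partial_w\Phi$ does not vanish. We may also assume that each $x_l$ with $l\neq i$ takes finitely many values on every geometric fibre of $y$.

Fix $y\in\F_q^{d-1}$ with a nonempty fibre. A rational point of the fibre is a smooth point of the plane curve $\Phi(\cdot,\cdot,y)=0$. It lies on only one geometric component $\{g=0\}$, which must then be defined over $\F_q$. Moreover $g$ involves $w$. All but $O(1)$ points of this component belong to the fibre, and on them the $x_l$ with $l\neq i$ are constant. So the component contributes at most $q\Vert f_i\Vert_{(D)}+O(1)$ to the sum defining $\Lambda_{Z^*}$, where $D=\deg\Phi$. There are $O(q^{d-1})$ components altogether, and (\ref{e:last}) follows.
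\end{proof}

\subsection{Consequences of the two conditions}

\begin{lem}\label{l:noactive}
A system that satisfies (A) and (G) has no active index.
\end{lem}
\begin{proof}
Let $\sum_lv_l(x_l)\,dx_l=0$ be an abelian relation, and regard the $v_l(x_l)$ as elements of $\overline K$. By (G), some $K$-automorphism sends $v_l(x_l)$ to any prescribed conjugate over $\C(x_l)$ and fixes the other coefficients. It preserves the relation, so it must fix $v_l(x_l)$ as well. Hence $v_l\in\C(t)$.

Let $\rho_1,\dots,\rho_e$ be a $\Z$-basis of the group generated by the residues of all the $v_l$. Partial fractions give
$$v_l\,dt=du_l+\sum_{a=1}^e\rho_a\frac{dg_{a,l}}{g_{a,l}},\qquad u_l\in\C(t),\ g_{a,l}\in\C(t)^\times.$$
Put $g_a=\prod_lg_{a,l}(x_l)$. Integrate the relation along a small loop around a prime divisor $E$ of a smooth projective model of $Z$. We find that $\sum_a\rho_a\operatorname{ord}_E(g_a)=0$. So every $g_a$ has trivial divisor, and is constant.

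Suppose that some $g_{a,l}$ is nonconstant, and choose $n$ such that it is not an $n$-th power in $\C(t)$. Choose $n$-th roots of $g_{a,1}(x_1),\dots,g_{a,k}(x_k)$. Their product is constant, but by (G) an automorphism moves the $l$-th root and fixes the others. This is impossible. Hence $v_l=u_l'$, and $\sum_lu_l(x_l)$ is constant. By (A), all the $v_l$ vanish.
\end{proof}

Let $\mathbf g=(g_1,\dots,g_k)$ consist of absolutely irreducible polynomials in $t,w$ that involve $w$ and have degree at most $D$, over a field of characteristic zero or greater than $D$. Let $\Delta_l(t)\neq0$ be the product of the leading coefficient and the discriminant of $g_l$ with respect to $w$. Put
$$Z_{\mathbf g}:=\{(z,w_1,\dots,w_k)\colon g_l(x_l(z),w_l)=0\text{ and }\Delta_l(x_l(z))\neq0\text{ for all }l\}.$$
This is a finite \'etale cover of a Zariski open subset of $Z$. Over $\C$ it is irreducible if and only if $\Gal(\overline K/K)$ acts transitively on the tuples of roots. Taking minimal polynomials of primitive elements of the $K_l$, we see that (G) holds if and only if every $Z_{\mathbf g}$ over $\C$ is irreducible.

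\begin{lem}\label{l:curves}
If (G) holds and the characteristic is large in terms of $D$, then $\Lambda_Z(\nu_{g_1},\dots,\nu_{g_k})=1+O_D(q^{-1/2})$ for all such $\mathbf g$ over $\F_q$.
\end{lem}
\begin{proof}
By Theorem \ref{A:con}, the tuples for which $Z_{\mathbf g}$ is not geometrically irreducible form a constructible set. It has no point of characteristic zero, so it has none of large characteristic. Apply Theorem \ref{A:LW} to $Z_{\mathbf g}$. The points at which some $\Delta_l(x_l)$ vanishes contribute $O_D(q^{-1})$ to $\Lambda_Z$.
\end{proof}

\begin{proof}[Proof of the ``if'' part of Theorem \ref{t:main}]
By multilinearity and symmetry, it suffices to show that $\Lambda_Z(f)\ll q^{-c}$ when the $f_l$ are bounded by $O(1)$ and $\E f_1=0$. By Lemma \ref{l:noactive}, Theorem \ref{t:inv} applies to every index.

For an index $l$, define the dual function
$$F(t)=q^{1-\dim Z}\sum_{z\colon x_l(z)=t}\ \prod_{j\neq l}f_j(x_j(z)).$$
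It is bounded by $O(1)$, and placing a function $h$ in position $l$ gives $\Lambda_Z$ the value $\E(hF)$. We have $\vert\Lambda_Z(f)\vert^2\ll\E(\overline FF)$. Applying Theorem \ref{t:inv} with $\overline F$ in position $l$, we obtain
$$\vert\Lambda_Z(f)\vert^4\ll\vert\E(\nu_gF)\vert+q^{-c}$$
for some $g$ of degree at most $D$. So we may replace $f_l$ by $\nu_g$, at the cost of a fourth power. Do this for $l=2,\dots,k$ in turn.

For $l=1$, the condition $\E f_1=0$ allows us to use $\overline{F-\E F}$ in place of $\overline F$. This replaces $f_1$ by $\nu_{g_1}-\E\nu_{g_1}$. Altogether,
$$\vert\Lambda_Z(f)\vert^{4^k}\ll\vert\Lambda_Z(\nu_{g_1}-\E\nu_{g_1},\nu_{g_2},\dots,\nu_{g_k})\vert+q^{-c}.$$
We have $\E\nu_{g_1}=1+O(q^{-1/2})$, and the constant function $1$ is $\nu_g$ for $g=w$. So the first term on the right is $O(q^{-1/2})$ by Lemma \ref{l:curves}.
\end{proof}

\section{Polynomial Schur patterns}\label{s:schur}

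We begin with a test for (G) that applies to any system.

\begin{lem}\label{l:ram}
Condition (G) holds if, for every index $l$,
\begin{enumerate}[(i)]
\item $\C(x_l)$ is algebraically closed in $K$;
\item for each $a\in\C$ there are prime divisors of $Z_\C$, on which $x_l=a$ and all the other $x_j$ are nonconstant, such that the orders of $x_l-a$ along them have greatest common divisor $1$.
\end{enumerate}
\end{lem}
\begin{proof}
Let $G_l=\Gal(K_l/\C(x_l))$ and let $H\subseteq\prod_lG_l$ be the image of $\Gal(\overline K/K)$. By (i), $H$ maps onto $G_l$, so $H\cap G_l$ is normal in $G_l$. Let $\sigma$ generate an inertia group of $G_l$ at $a$, and let $E$ be a divisor as in (ii), along which $x_l-a$ has order $n$. The inertia group of $E$ maps onto a conjugate of $\langle\sigma^n\rangle$ in $G_l$. It acts trivially on $K_j$ for $j\neq l$, because the valuation of $E$ is trivial on $\C(x_j)$. Hence $\sigma^n\in H\cap G_l$, and (ii) gives $\sigma\in H\cap G_l$. The inertia groups at finite points generate $G_l$, since $\C$ is simply connected. So $H$ contains every $G_l$.
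\end{proof}

For the rest of this section, $P$ satisfies none of (a), (b), (c). Put
$$(\ell_1,\ell_2,\ell_3)=(x,y,x+y),\qquad e_1=(0,1),\quad e_2=(1,0),\quad e_3=(1,-1).$$
Then $\ell_i(e_i)=0$. Let $\partial_i$ be the derivative along $e_i$. Call an irreducible curve \emph{special} if some $\ell_i$ is constant on it. Our assumptions have the following consequences.
\begin{itemize}
\item Since (a) fails, $\partial_iP\neq0$ for each $i$.
\item Since (b) fails, each curve $P=a$ has non-special components, and their multiplicities have greatest common divisor $1$.
\item Since (c) fails, $\C(P)$ is algebraically closed in $\C(x,y)$ by Theorem \ref{A:irr}.
\end{itemize}

\begin{defn}[The cube system]
Let $\Box_P$ be the system on $\A^5=\{(z,h_1,h_2,h_3)\colon z\in\A^2\}$ with the eight functions
$$x_\omega=P(z_\omega),\qquad z_\omega=z+\sum_{i=1}^3\omega_ih_ie_i,\qquad\omega\in\{0,1\}^3.$$
\end{defn}

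The substitutions $(z,h_i)\mapsto(z+h_ie_i,-h_i)$ permute these functions transitively.

\begin{lem}\label{l:five}
The system $\Box_P$ is $5$-independent.
\end{lem}
\begin{proof}
First consider a face of the cube. Take linear coordinates $(s,t)$ on the plane whose axes have the two directions of the face. The four functions on the face are $P(s_a,t_b)$ for $a,b\in\{0,1\}$. Their Jacobian with respect to $s_0,s_1,t_0,t_1$ vanishes identically if and only if $\rho=P_s/P_t$ satisfies
$$\rho(s_0,t_0)\rho(s_1,t_1)=\rho(s_0,t_1)\rho(s_1,t_0).$$
Suppose that it does. Then $\rho=A(s)/B(t)$ with $A,B$ rational, and the closed form $\theta=A\,ds+B\,dt$ equals $R\,dP$ for a rational function $R\neq0$. Since $dR\wedge dP=0$, the function $R$ is algebraic over $\C(P)$. So $R=v(P)$ with $v$ rational. A pole of $v$ at $a\in\C$ would give $\theta$ a pole along every component of $P=a$, whereas $\theta$ has poles only along special lines. Hence $v=u'$ for a nonconstant polynomial $u$. Then $d(u(P))=\theta$ gives $\partial_s\partial_tu(P)=0$, which is an instance of (a). So the Jacobian of every face is nonzero.

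Now let $J$ be a set of five vertices. The other three vertices contain edges in at most two directions. Hence there is a direction $i$ such that $J$ meets all four edges in that direction. Exactly one of these edges lies in $J$. Evaluate the Jacobian matrix of $x_J$ at $h_i=0$, and subtract the two rows that belong to this edge. The resulting row has a value of $\partial_iP$ in the column of $h_i$, and zeros elsewhere. The complementary minor is the Jacobian of a face. So the determinant is not identically zero.
\end{proof}

\begin{lem}\label{l:AG}
The system $\Box_P$ satisfies (A) and (G).
\end{lem}
\begin{proof}
In the coordinates $(z_\omega,h_1,h_2,h_3)$, condition (i) of Lemma \ref{l:ram} is the statement that $\C(P)$ is algebraically closed in $\C(x,y)$. Let $C$ be a non-special component of $P=a$, and let $E=\{z_\omega\in C\}$. For $\omega'\neq\omega$, the image of $E$ under $z_{\omega'}$ contains $C+\C e_i$ for some $i$, and this set is dense in the plane. So $x_{\omega'}$ is nonconstant on $E$. This proves condition (ii), and hence (G).

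Suppose that $\sum_\omega u_\omega(x_\omega)$ is constant. If $u_\omega$ had a pole at $a\in\C$, then exactly one term would have a pole along the divisor $E$ above. So the $u_\omega$ are polynomials. If one of them is nonconstant, we may assume by symmetry that it is $u=u_{(1,1,1)}$. Differentiating in $h_1$, $h_2$ and $h_3$ gives $\partial_1\partial_2\partial_3u(P)=0$. On forms of degree $n$, the kernel of $\partial_1\partial_2\partial_3$ has dimension $\min(3,n+1)$ and is spanned by $\ell_1^n,\ell_2^n,\ell_3^n$. Thus (a) holds, a contradiction.
\end{proof}

\begin{proof}[Proof of the ``if'' part of Theorem \ref{t:schur}]
Put $F_0=F-\E F$. The function $f_i\circ\ell_i$ is invariant under translations along $e_i$. So three applications of the Cauchy--Schwarz inequality bound the eighth power of the modulus of the left side of (\ref{e:schur}) by
$$\E_{z,h_1,h_2,h_3}\prod_{\omega\in\{0,1\}^3}\mathcal C^{\omega_1+\omega_2+\omega_3}F_0(P(z_\omega)),$$
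where $\mathcal C$ is complex conjugation. By Lemmas \ref{l:five} and \ref{l:AG}, Theorem \ref{t:main} applies to $\Box_P$ with $k=8$ and $m=5$. As $\E F_0=0$, the average is $O(q^{-c})$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{c:col}]
Choose $a_1,\dots,a_R\in\F_q$ independently and uniformly, where $R$ is the $r$-colour Ramsey number of a triangle. Colour the pair $i<j$ by the colour of $a_j-a_i$. There is always a monochromatic triangle, so some colour class $A$ contains $\gg_rq^2$ triples $(x,y,x+y)$. In particular $\vert A\vert\gg_rq$. Now apply (\ref{e:schur}) with all four functions equal to $1_A$.

Let $P=x^2y^2+x+y$. As a polynomial in $y$, $P-a$ is primitive, and its discriminant $1-4x^2(x-a)$ is not a square. So $P-a$ is irreducible for all $a$, which excludes (b) and (c). The leading form of $u(P)$ is a multiple of $(xy)^{2n}$ with $n\geq1$. It is not a combination of $x^{4n}$, $y^{4n}$ and $(x+y)^{4n}$, which excludes (a).
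\end{proof}

\appendix

\section{Results from algebraic geometry}\label{s:A}

\begin{thm}[Lang--Weil \cite{LW}]\label{A:LW}
Let $\mathcal X\to\mathcal S$ be a morphism of schemes of finite type over $\Z$. A $d$-dimensional fibre over a point of $\mathcal S(\F_q)$ has $O(q^d)$ rational points. If it is geometrically irreducible, it has $q^d+O(q^{d-1/2})$ of them. The constants depend only on the morphism.
\end{thm}

\begin{thm}[{\cite[\S9, especially 9.7.7]{EGA}}]\label{A:con}
For such a morphism, the points of $\mathcal S$ whose fibre is geometrically irreducible of a given dimension form a constructible set. A constructible subset of $\mathcal S$ that has no point of characteristic zero lies over finitely many primes.
\end{thm}

\begin{thm}[see {\cite[\S4.5]{EGA}} and {\cite[Chapter 3]{Sch}}]\label{A:irr}
In characteristic zero, a dominant morphism $Z\to X$ of integral varieties has geometrically irreducible generic fibre if and only if the function field of $X$ is algebraically closed in that of $Z$. For a nonconstant polynomial $P\colon\A^2_\C\to\A^1_\C$, this holds if and only if $P$ is not of the form $u(Q)$ with $\deg u\geq2$.
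\end{thm}

\begin{thm}[Weil \cite{Weil}]\label{A:weil}
If $u\in\F_p(t)$ is nonconstant of degree at most $D<p$, then $\sum_te^{2\pi iu(t)/p}\ll_Dp^{1/2}$, where the sum omits the poles.
\end{thm}

\section{The converse of the mixing criterion}\label{s:B}

We show that each obstruction produces a discrepancy $\gg1$ for infinitely many primes $q=p$. By the Nullstellensatz and Theorem \ref{A:con}, an obstruction that exists over $\C$ also exists over a number field. In each case we let $p$ be a large prime that splits completely in that field.

\begin{proof}[Proof of the ``only if'' part of Theorem \ref{t:main}]
If (A) fails, take $f_l(t)=e^{2\pi iu_l(t)/p}$, with the value $0$ at the poles. Then $\vert\Lambda_Z(f)\vert=1+O(p^{-1/2})$, while some $\E f_l$ is $O(p^{-1/2})$ by Theorem \ref{A:weil}.

If (G) fails, choose $\mathbf g$ with $Z_{\mathbf g}$ reducible, and take the number field large enough to define its geometric components. Theorem \ref{A:LW} gives $\Lambda_Z(\nu_{g_1},\dots,\nu_{g_k})\geq2-O(p^{-1/2})$ and $\E\nu_{g_l}=1+O(p^{-1/2})$. The functions $\nu_{g_l}$ are bounded independently of $p$, so (\ref{e:mix}) fails.
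\end{proof}

\begin{proof}[Proof of the ``only if'' part of Theorem \ref{t:schur}]
In case (a), let $F,f_1,f_2,f_3$ be the compositions of $t\mapsto e^{2\pi it/p}$ with $u,-\alpha,-\beta,-\gamma$. In case (b), include the $n$-th roots of unity in the number field, and let $\chi$ be a multiplicative character of order $n$. Take $F(t)=\chi(t-a)$, and let $f_1,f_2,f_3$ be the compositions of $\overline\chi$ with $\alpha,\beta,\gamma$. In both cases $f_1(x)f_2(y)f_3(x+y)F(P(x,y))=1$ outside $O(p)$ points, and $\E F=O(p^{-1/2})$.

In case (c), let the number field define a component of the curve $(u(s)-u(t))/(s-t)=0$. Then there are $\gg p$ pairs $s\neq t$ with $u(s)=u(t)$. So the density of $u(\F_p)$ is bounded away from $1$. Take $F$ to be its indicator function and $f_1=f_2=f_3=1$. Since $F(P(x,y))=1$ everywhere, (\ref{e:schur}) fails.
\end{proof}

\end{document}
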